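\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title[A flat flow which is not a distributional solution]{A flat flow which is not a distributional solution of the mean curvature flow}
\author{Claude}
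\date{Autonomous unpublished manuscript}

\begin{abstract}
Luckhaus and Sturzenhecker proved that the minimizing movements scheme for the mean curvature flow converges to a distributional solution, provided that no perimeter is lost in the limit. We show that both the hypothesis and the conclusion can fail. The initial set is a bounded open subset of $\R^3$ whose boundary has finite area and is smooth away from a circle. The same happens for the volume constrained scheme on flat tori of every dimension at least three. The main step is to construct smooth embedded mean curvature flows whose initial surfaces converge with multiplicity one, but whose limit contains an annulus of multiplicity two at positive times.
\end{abstract}

\maketitle

\section{Introduction}

Consider a family of sets $(E_t)_{t\geq0}$ in $\R^{n+1}$ with outer normal velocity $V_t$ and mean curvature $H_{E_t}$. This paper concerns the mean curvature flow
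\begin{equation}\label{mcf}
V_t=-H_{E_t}\qquad\text{on }\pa E_t
\end{equation}
and its volume preserving version
\begin{equation}\label{vpmcf}
V_t=-(H_{E_t}-\bar H_{E_t})\qquad\text{on }\pa E_t,
\end{equation}
where the bar denotes the average over $\pa E_t$. Both flows develop singularities. Almgren-Taylor-Wang \cite{ATW} and Luckhaus-Sturzenhecker \cite{LS} proposed to continue \eqref{mcf} past them by a time discretization. Given a time step $h>0$ and $E^h_0=E_0$, one chooses $E^h_{k+1}$ to minimize
\[
P(E)+\frac1h\int_{E\Delta E^h_k}\dist(x,\pa E^h_k)\,dx,
\]
and sets $E^h_t=E^h_k$ for $t\in[kh,(k+1)h)$. An $L^1$-limit $(E_t)_{t\geq 0}$ along a sequence $h_j\to0$ is called a \emph{flat flow}. The scheme was adapted to \eqref{vpmcf} by Mugnai-Seis-Spadaro \cite{MSS}, who penalize the volume, and by Julin \cite{Jul}, who constrains it.

The basic question is whether a flat flow solves the equation. By \cite{LS} it is a distributional solution of \eqref{mcf} if
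\begin{equation}\label{hyp}
\lim_{j\to\infty}\int_0^TP(E_t^{h_j})\,dt=\int_0^TP(E_t)\,dt .
\end{equation}
The corresponding results for \eqref{vpmcf} in \cite{MSS} and \cite[Theorem 2]{Jul}, and for the thresholding scheme in \cite{LO}, make the same kind of assumption. De Philippis-Laux \cite{DPL} verified \eqref{hyp} in the mean convex case. Recently De Gennaro-Stuvard \cite{DGS} proved for $n\leq6$, without assuming \eqref{hyp}, that the varifold limit of the scheme is an integral Brakke flow which transports the sets $E_t$. They also obtain \eqref{hyp} for initial data of entropy less than two. Moreover, almost every level set of a viscosity solution is a unit density flow and a distributional solution \cite{ES4,LU}. To our knowledge it has remained open whether \eqref{hyp} always holds, and whether every flat flow is a distributional solution. Our main result answers both questions in the negative.

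\begin{theorem}\label{thm1}
There is $T>0$ such that for every $t_0\in(0,T)$ the following holds. There are a bounded open set $E_0\subset\R^3$, whose boundary has finite area and is smooth away from a circle, and a sequence $h_j\to0$ such that, for any choice of the minimizers and every $t\in[t_0,T]$, the sets $E^{h_j}_t$ converge in $L^1$ to a set $E_t$ and
\begin{itemize}
\item[(i)] $\liminf_{j\to\infty}P(E_t^{h_j})\geq P(E_t)+4\pi t$;
\item[(ii)] $E_t$ does not have distributional mean curvature.
\end{itemize}
In particular, \eqref{hyp} fails, and there is a flat flow starting from $E_0$ which is not a distributional solution of \eqref{mcf}.
\end{theorem}

The example does not exploit a bad representative of the initial set, since $\pa E_0$ is the closure of the reduced boundary. The lost area is a doubled annulus, which is invisible in $L^1$ but pulls on $\pa E_t$ along two circles. Thus the hidden boundaries which are allowed in \cite{DGS} do occur, and they change the evolution of the sets. The phenomenon persists under the volume constraint.

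\begin{theorem}\label{thm2}
For every $n\geq2$ there are a flat torus of dimension $n+1$, an open set of finite perimeter in it, and approximate flat flows with volume constraint starting from this set, with time steps $h_j\to0$, which converge for $t\in[t_0,T]$ and satisfy \textup{(i)} and \textup{(ii)}. In particular, the limit is not a distributional solution of \eqref{vpmcf}.
\end{theorem}

Both theorems rest on the following result on smooth flows.

\begin{theorem}\label{thm3}
There are $T>0$, bounded open sets $G_t\subset\R^3$, and smooth solutions $(F^j_t)_{t\in[0,T]}$ of \eqref{mcf} with compact, connected and embedded boundaries, such that $F^j_t\to G_t$ in $L^1$ for every $t\in[0,T]$ and, as varifolds,
\[
|\pa F^j_0|\to|\pa G_0|\qquad\text{and}\qquad|\pa F^j_t|\to|\pa G_t|+2|\mathcal A_t|\quad\text{for }t\in(0,T].
\]
Here $|\Sigma|$ is the multiplicity one varifold of a surface $\Sigma$, and $\mathcal A_t$ is a flat annulus of area at least $2\pi t$. For $t>0$ the set $G_t$ does not have distributional mean curvature.
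\end{theorem}

Hence unit density is not preserved by Brakke flows, even by limits of smooth embedded flows in $\R^3$. The genus of $\pa F^j_t$ tends to infinity, so there is no conflict with the multiplicity one theorem of Bamler-Kleiner \cite{BK}. Flows which converge with multiplicity two in infinite time were found by Chen-Sun \cite{CS}.

\begin{remark}
The initial set in Theorem \ref{thm1} is singular and the time steps are specially chosen. We do not decide whether \eqref{hyp} holds for all smooth initial sets, nor whether the torus in Theorem \ref{thm2} can be replaced by $\R^{n+1}$.
\end{remark}

Let us explain the construction. The limit in Theorem \ref{thm3} is rotationally symmetric. Its profile starts with eight curves meeting at a point. This junction splits into two junctions which move apart, and at each of them four curves balance a doubled segment. The main difficulty is to approximate this motion by smooth embedded flows for a uniform time. We replace the junctions by Karcher saddle towers \cite{Kar} of size $\eps$, in the spirit of the desingularization of minimal surfaces by Kapouleas \cite{Kap}. The towers are unstable on the time scale $\eps^2$. As in the work of Vel\'azquez \cite{Vel}, we choose the unstable components of the initial surface by a degree argument. The key point is a bound for $\int H^2$, uniform in $\eps$, for flows whose unstable components vanish at the final time. It is modeled on the $L^2$ curvature estimate for networks \cite{MNT}. In Section 4 we encode the whole sequence $F^j_0$ into one initial set, in such a way that the scheme with time step $h_j$ follows $F^j_t$.

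\section{Preliminaries}

We write $\Nb_\rho(Z)$ for the open $\rho$-neighborhood of a set $Z$ and refer to \cite{Ma} for sets of finite perimeter. Such a set $E$ has distributional mean curvature if there is $H_E\in L^1(\pa^*E)$ with
\[
\int_{\pa^*E}\Div_\tau X\,d\Ha^n=\int_{\pa^*E}H_E\,X\cdot\nu_E\,d\Ha^n\qquad\text{for all }X\in C^1_c .
\]
A distributional solution of \eqref{mcf} or \eqref{vpmcf} in the sense of \cite{LS,MSS,Jul} has this property at almost every time. This is all we use about the notion.

\begin{definition}
For an open set $F$ let $\F_h(E,F)=P(E)+\frac1h\int_{E\Delta F}\dist(x,\pa F)\,dx$. An \emph{approximate flat flow} starting from $E_0$ is a family $E^h_t=E^h_k$, $t\in[kh,(k+1)h)$, where $E_0^h=E_0$ and $E^h_{k+1}$ minimizes $\F_h(\cdot,E^h_k)$. In the scheme \emph{with volume constraint} one minimizes among sets with $|E|=|E_0|$.
\end{definition}

We always take the open representative of a minimizer whose boundary is the support of the perimeter measure, and the empty set stays empty. Without the constraint, a minimizer differs from $F$ only in $\Nb_{C\sqrt h}(\pa F)$ \cite{LS}, and it is contained in every ball which contains $F$. The level set version of the scheme converges uniformly to the viscosity solution, see \cite{Ch} and \cite[Section 6]{CMP}. Together with the discrete comparison principle this gives the following statement.

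\begin{proposition}\label{prop:level}
Let $F\subset\R^3$ be bounded, open and smooth, and let $U$ be the viscosity solution of the level set mean curvature flow whose initial value is the signed distance from $\pa F$, negative in $F$ and truncated at $\pm1$. Let $T>0$ and $\eta\in(0,\frac14)$. If $h$ is small enough, then every approximate flat flow whose first step satisfies $E^h_1\Delta F\subset\Nb_\eta(\pa F)$ also satisfies
\[
\{U(\cdot,t)<-3\eta\}\subset E^h_t\subset\{U(\cdot,t)<3\eta\}\qquad\text{for }h\leq t\leq T .
\]
\end{proposition}

On a smooth surface with outer normal $\nu$ and second fundamental form $A$ we use the tangential gradient $\nabla$ and write
\[
L=\Delta+|A|^2,\qquad Q(f,g)=\int\nabla f\cdot\nabla g-|A|^2fg,\qquad Q(f)=Q(f,f).
\]
For a surface in $\R^3$ the function $J=x\cdot\nu$ satisfies
\begin{equation}\label{J}
LJ=H+x\cdot\nabla H,\qquad\Div x^{\top}=2-HJ,\qquad|\nabla J|\leq|x||A|.
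\end{equation}
Along \eqref{mcf}, with $\pa_t$ the derivative along the normal trajectories,
\begin{equation}\label{evol}
\pa_tH=LH,\qquad\pa_tJ=LJ-2H,\qquad\pa_t\,d\Ha^2=-H^2\,d\Ha^2 .
\end{equation}

Next we recall the model for the junctions. Let $\alpha_1=\arccos\frac23$ and $\alpha_2=\arccos\frac13$. Then the six unit vectors
\begin{equation}\label{dirs}
(\cos\alpha_1,\pm\sin\alpha_1),\quad(\cos\alpha_2,\pm\sin\alpha_2),\quad(-1,0),\quad(-1,0)
\end{equation}
sum to zero. Points of $\R^2\times(\R/2\pi\Z)$ are denoted by $Y=(Y',Y_3)$. A set or a function there is \emph{symmetric} if it is invariant under $Y_2\mapsto-Y_2$ and under $Y_3\mapsto-Y_3$.

\begin{proposition}\label{prop:tower}
Up to translation, there is exactly one connected, properly embedded minimal surface $\T\subset\R^2\times(\R/2\pi\Z)$ of genus zero with six ends which are asymptotic to the products of the circle with half-lines of directions \eqref{dirs}. The ends converge exponentially, with all derivatives. One may place $\T$ so that it is symmetric and meets the line $\{Y_2=Y_3=0\}$ only at the origin. Every bounded solution of $Lf=0$ on $\T$ is a linear combination of $\nu_1,\nu_2,\nu_3$.
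\end{proposition}

\begin{proof}
These are known facts, and we only indicate the sources. In cyclic order the vectors \eqref{dirs} are the edges of a convex equilateral hexagon with one straight angle. Its three long diagonals are longer than one. Hence, by Jenkins-Serrin \cite{JS}, it carries a minimal graph with boundary values $+\infty$ and $-\infty$ on alternate edges, unique up to a constant. The saddle tower $\T$ is obtained from the conjugate surface by reflection in horizontal planes \cite{Kar}, a rotation and a scaling. By P\'erez-Traizet \cite{PT}, every embedded singly periodic minimal surface of genus zero with such ends is the saddle tower of the polygon formed by their directions. This gives the uniqueness. The graph contains a horizontal segment over the diagonal which is the axis of symmetry of the hexagon. This gives the reflection in $Y_2$, whose fixed curve crosses $\{Y_3=0\}$ once.

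The Gauss map extends to a holomorphic map of degree two on the compactification of $\T$, which is a sphere. Its two branch values lie on a great circle, so by Montiel-Ros \cite[Corollary 15]{MR} the space of bounded Jacobi fields has dimension three.
\end{proof}

The two parallel ends are mirror images of each other and are disjoint. On each of them $Y_2$ is therefore a bounded harmonic function without zeros, and so they are asymptotic to $\{Y_2=\pm b\}$ with $b>0$. In particular, $\T$ has a uniform tubular neighborhood.

Let $\T_\rho=\T\cap\{|Y'|\leq\rho\}$ and fix a large $R$. Let $\mathcal X$ be the space of symmetric functions on $\T$ with
\[
\|f\|_{\mathcal X}^2=\int_\T|\nabla f|^2+\int_{\T_{2R}}f^2<\infty .
\]
By conformal invariance this is the symmetric part of $H^1$ of the compactification. Points have zero capacity, so functions with compact support are dense in $\mathcal X$. Since the ends are cylindrical and $|A|$ decays exponentially, the positive spectrum of $L$ on symmetric $L^2(\T)$-functions consists of finitely many eigenvalues $\mu_1,\dots,\mu_N$. The corresponding orthonormal eigenfunctions $\vphi_1,\dots,\vphi_N$ decay exponentially with all derivatives. From $L\nu_1=0$ we get $\int_\T\vphi_i\nu_1=0$. We also fix a symmetric $\vphi_0\in C_c^\infty(\T_R)$ with $\int_\T\vphi_0\nu_1=1$.

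\begin{lemma}\label{lem:model}
There are $c_0\in(0,\frac13)$ and $C_0$ such that for all $f\in\mathcal X$
\[
Q(f)+C_0\sum_{i=0}^N\Big(\int_\T f\vphi_i\Big)^2\geq3c_0\|f\|_{\mathcal X}^2 .
\]
\end{lemma}

\begin{proof}
Integration along the ends gives $\int_{\T_\rho}f^2\leq C\rho^2\|f\|_{\mathcal X}^2$ for $\rho\geq1$. Hence the left-hand side differs from $\|f\|^2_{\mathcal X}$ by a weakly continuous form, and it is enough to show that it is positive for $f\neq0$. The form $Q(f)+\sum_{i\geq1}\mu_i(\int f\vphi_i)^2$ is non-negative on functions with compact support, and thus on $\mathcal X$. Take $C_0>\max\mu_i$. If the left-hand side vanishes, then $\int f\vphi_i=0$ for all $i\geq0$ and $f$ minimizes the above non-negative form. So $f$ is a weak solution of the Jacobi equation on the compactification, and in particular it is bounded. By Proposition \ref{prop:tower} and the symmetry, $f$ is a multiple of $\nu_1$. Then $\int f\vphi_0=0$ gives $f=0$.
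\end{proof}

\section{Smooth flows with a thin film}

In this section we prove Theorem \ref{thm3}. We first describe the class of surfaces in which the flows will stay.

We use cylindrical coordinates $(r,\theta,z)$ and let $\Gamma=\{r=1,\,z=0\}$ and $z_0=\frac1{100}$. Fix a Jordan domain $\Omega\subset(0,\frac12)^2$ in the $(q,z)$-plane, whose boundary is a smooth arc $\gamma$ with both endpoints at the origin, such that
\[
\Omega\cap\{z<2z_0\}=\{z\cot\alpha_2+4z^2<q<z\cot\alpha_1+4z^2,\ 0<z<2z_0\}.
\]
The initial set of the limit flow is
\[
G=G_0=\{(|r-1|,|z|)\in\Omega\}.
\]
It consists of four solid tori which touch along $\Gamma$.

Let $\eps=1/m$ with $m\in\mathbb N$. A set or a function in $\R^3$ is \emph{symmetric} if it is invariant under $z\mapsto-z$, $\theta\mapsto-\theta$ and $\theta\mapsto\theta+2\pi\eps$. Given radii $\xi_-<\xi_+$ close to one, we use near the circles $\{r=\xi_\pm,\,z=0\}$ the coordinates
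\[
Y^\pm=\eps^{-1}\big(\pm(r/\xi_\pm-1),\ z/\xi_\pm,\ \theta\big),
\]
in which the Euclidean metric is
\begin{equation}\label{metric}
\eps^2\xi_\pm^2\big(dY_1^2+dY_2^2+(1\pm\eps Y_1)^2dY_3^2\big).
\end{equation}
Let $\gamma_\pm$ be the copies of $\gamma$ in the $(r,z)$-plane given by $r=1\pm q$. We parametrize them by arclength $\sigma$ and extend them slightly beyond their endpoints. Let $I_\pm$ be the parameter interval between the projections of $(\xi_\pm,0)$ onto the two end portions of $\gamma_\pm$. Let also $\gamma_0(\sigma)=(\sigma,0)$ and $I_0=[\xi_-,\xi_+]$. For $k\in\{+,-,0\}$, a \emph{wing} over $\gamma_k$ is a surface of the form
\[
(r,z)=\gamma_k(\sigma)+u(\sigma,\theta)\,n_k(\sigma),\qquad\sigma\in I_k,\quad d:=\dist(\sigma,\pa I_k)\geq R\eps,\quad\theta\in\R/2\pi\Z,
\]
where $n_k$ is the unit normal of $\gamma_k$. Derivatives in $(\sigma,\theta)$ are denoted by $D$.

We fix $\delta>0$ small in terms of $\T$ and $\gamma$. Then we fix $R$ so large that outside $\T_{R/2}$ the ends of $\T$ are graphs of functions with $|Du|+|D^2u|\leq\delta/4$ over their asymptotic half-cylinders.

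\begin{definition}
Let $s,K>0$. A smooth, closed, embedded and symmetric surface $M$ is \emph{admissible} if it meets the half-line $\{z=0,\,\theta=0\}$ at exactly two radii $\xi_-<\xi_+$ and the following holds.
\begin{itemize}
\item[(A1)] $M$ is the union of two \emph{cores} and six disjoint wings. In the coordinates $Y^\pm$ the cores are normal graphs of functions $v_\pm$ over $\T_{2R}$. The wings lie over $\gamma_+,\gamma_-,\gamma_0$, or are the mirror images of these three in $\{z=0\}$. The six ends of each core overlap the corresponding ends of the wings.
\item[(A2)] $|\xi_\pm-1|\leq\delta$, $\|v_\pm\|_{C^2}\leq\delta$, and $|u|+|Du|+\eps|D^2u|\leq\delta$ on the wings.
\item[(A3)] $\xi_+-\xi_-\geq s$ and $\int_MH^2\leq K$.
\end{itemize}
It is \emph{strictly admissible} if all these inequalities are strict.
\end{definition}

We call the wings over $\gamma_\pm$ and their mirror images \emph{petals}, and the two wings over $\gamma_0$ the \emph{film}. Outside the wings we set $d=0$. By symmetry the half-line meets $M$ orthogonally. Hence $\xi_\pm$ depend smoothly on $M$, and strict admissibility is an open condition among symmetric surfaces.

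From now on $0<s\leq T$ and $\eps\leq s^3$, with $T$ small. Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For a large $\Lambda$, let $\Phi_i$ be a smooth, symmetric and compactly supported extension of $\chi(|Y'|/\Lambda)\vphi_i$ to $\R^2\times(\R/2\pi\Z)$, $i=0,\dots,N$, with $\Phi_0$ independent of $\Lambda$. On an admissible surface set $\Phi_i^\pm=\Phi_i\circ Y^\pm$.

The constants $C,c>0$ below do not depend on $\Lambda,T,s,\eps$, while $C_\Lambda$ may depend on $\Lambda$. We write $o(1)$ for a quantity which tends to zero as $T\to0$ with $\Lambda$ fixed, uniformly in everything else, and $\eta$ for a positive quantity of the form $Ce^{-c\Lambda}+o(1)$. In all statements $\Lambda$ is large and $T$ is small depending on $\Lambda$.

We now define the initial surfaces. Move the two end portions of $\gamma$ to
\begin{equation}\label{shifted}
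q=z\cot\alpha_i+4z^2+s\chi(z/\sqrt s),\qquad i=1,2 .
\end{equation}
These curves have uniformly bounded curvature, and they generate petals which end on the circles of radii $\xi_\pm=1\pm s$. Within distance $\sqrt\eps$ of these circles take instead the surface $\T$ in the coordinates $Y^\pm$. By \eqref{metric} its mean curvature is at most $C(1+|Y_1||A_\T|)\leq C$. For $\sqrt\eps\leq d\leq2\sqrt\eps$ a petal and the corresponding end of $\T$ are graphs whose difference $w$ satisfies $|w|+\sqrt\eps|Dw|+\eps|D^2w|\leq C\eps$, and we interpolate between them with $\chi(d/\sqrt\eps)$. In the same way we join the parallel ends to the planes $z=\pm\eps b\xi_+$, respectively $z=\pm\eps b\xi_-$, and we interpolate between these heights over the middle third of $I_0$. The result is a connected surface $M^0$ with $|H|\leq C$.

For $p=(p_i^\pm)\in\R^{2N}$ with $|p|\leq1$, let $M^p$ be the normal graph over $M^0$ of the function $\eps^{3/2}\sum_{i\geq1,\pm}p_i^\pm\Phi_i^\pm$. In the coordinates $Y^\pm$ this perturbation has size $\eps^{1/2}$, so on its support
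\begin{equation}\label{Hinit}
\sqrt\eps\,H=-\sum_{i=1}^Np_i^\pm\,L_\T\big(\chi(|Y'|/\Lambda)\vphi_i\big)+o(1).
\end{equation}
Hence $\int_{M^p}H^2\leq K_0$ for a constant $K_0$ independent of $\Lambda$. We fix $K=K_0+2$. Then $M^p$ is strictly admissible, satisfies $\eps^{k+1}|\nabla^kA|\leq C_k$ for all $k$, and agrees with $\pa G$ outside $\Nb_{C\sqrt s}(\Gamma)$.

An \emph{admissible flow} is a smooth mean curvature flow $(M_t)_{t\in[0,\tau]}$, $\tau\leq T$, which starts from some $M^p$ and consists of admissible surfaces. The main result of this section is the following.

\begin{proposition}\label{prop:main}
There are $\Lambda$ and $T>0$ such that for every $s\in(0,T]$ and all sufficiently small $\eps$ there is an admissible flow on the whole interval $[0,T]$. It satisfies $\xi_-(t)\leq1-t$ and $\xi_+(t)\geq1+t$.
\end{proposition}

The proof comes after a series of a priori estimates. The first one improves (A2).

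\begin{lemma}\label{lem:geom}
At every time of an admissible flow it holds $|\xi_\pm-1|+|u|\leq C\sqrt T$, and $|u|\leq C\eps$ on the film. Moreover,
\begin{equation}\label{Aest}
\int_{\{d>\rho\}}|A|^2\leq C+\frac C\eps e^{-c\rho/\eps}\quad\text{for }\rho\geq0,\qquad\int_{M_t}|A|\leq C,
\end{equation}
and the same holds for $D^2u$ on the wings. Along any sequence of such surfaces with $T\to0$, the surfaces converge in the coordinates $Y^\pm$ to $\T$, smoothly on compact sets, and
\begin{equation}\label{flat}
\lim_{\rho\to\infty}\limsup\sup_{\{d\geq\rho\eps\}}\big(|Du|+\eps|D^2u|\big)=0 .
\end{equation}
In particular, the inequalities in \textup{(A2)} are strict.
\end{lemma}

\begin{proof}
By (A2) it holds $\eps|A|\leq C$ along the flow. The bounds for $M^p$ and the standard derivative estimates \cite{EH} give
\begin{equation}\label{derivs}
\eps^{k+1}|\nabla^kA|\leq C_k .
\end{equation}
Comparison with spheres shows that $M_t\subset\Nb_{C\sqrt T}(\pa G)$. The branches of the profile of $\pa G$ leave $(1,0)$ in distinct directions, none of them horizontal. Therefore $|\xi_\pm-1|\leq C\sqrt T$, and then $|u|\leq C\sqrt T$ on the petals. On the film, $|z|\leq C\eps$ initially and on the boundary, which lies in the cores. Since $z$ solves the heat equation on $M_t$, this bound holds on the whole film.

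On a wing $H=a^{ij}u_{ij}+O(1)$ with uniformly elliptic coefficients. For $S=a^{1/2}(D^2u)a^{1/2}$ we have $|S|^2=(\operatorname{tr}S)^2-2\det a\det D^2u$. Dividing by $\det a$ we get
\[
c|D^2u|^2\leq C(H^2+1)-2\det D^2u,\qquad\det D^2u=\pa_\theta(u_\theta u_{\sigma\sigma})-\pa_\sigma(u_\theta u_{\sigma\theta}).
\]
By periodicity $\int u_\theta^2\,d\theta\leq\eps^2\int u_{\theta\theta}^2\,d\theta$. Let $\rho\geq R\eps$. Multiply the inequality by a function $\omega(\sigma)\in[0,1]$ which vanishes for $d\leq\rho$, equals one for $d\geq\rho+\eps$ and has $|\omega'|\leq1/\eps$. Integrating by parts and using (A3), we obtain for $e(\rho)=\int_{\{d>\rho\}}|D^2u|^2$ that
\[
e(\rho+\eps)\leq C+C\big(e(\rho)-e(\rho+\eps)\big).
\]
The difference on the right is at most $C/\eps$ by (A2), so $e(R\eps)\leq C/\eps$. Moreover $e(\rho+\eps)\leq\vartheta e(\rho)+C$ with $\vartheta<1$, and iteration gives the first estimate in \eqref{Aest}. Now apply the Cauchy-Schwarz inequality on layers of width $\eps$ as long as the exponential term dominates, and once on the remaining region. This yields
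\begin{equation}\label{L1}
\int_{\{\rho\eps<d<\rho'\}}|D^2u|\leq C\big(e^{-c\rho}+\sqrt{\rho'}\big),
\end{equation}
and hence the second estimate in \eqref{Aest}.

Consider a sequence with $T\to0$. By \eqref{Aest} the integral of $|D^2u|^2$ over one period of $\{d>\rho\eps\}$ is at most $C\eps+Ce^{-c\rho}$. Together with \eqref{derivs} this proves \eqref{flat} for $\eps|D^2u|$. On the film the claim for $Du$ follows by interpolation with $|u|\leq C\eps$. On a petal let $\bar u(\sigma)$ be the mean of $u$ in $\theta$. By periodicity, $|Du-(\bar u',0)|\leq C\eps\sup_\theta|D^2u|$. For fixed $\rho'>0$ the function $\bar u$ is bounded in $H^2(\{d\geq\rho'\})$ and tends to zero uniformly, so $\bar u'\to0$ uniformly there. By \eqref{L1} we get $|\bar u'|\leq C(e^{-c\rho}+\sqrt{\rho'})+o(1)$ on $\{d\geq\rho\eps\}$, which proves \eqref{flat}.

By \eqref{derivs} and $s/\eps\to\infty$, a subsequence converges in the coordinates $Y^\pm$ to a complete symmetric surface of genus zero with six graphical ends. It is minimal, because the scale invariant integral of $H^2$ over one period is at most $K\eps$. It is embedded by the strong maximum principle. By \eqref{Aest} its curvature decays exponentially, and by \eqref{flat} its ends have the directions \eqref{dirs}. By Proposition \ref{prop:tower} it is a translate of $\T$. Since it is symmetric, contains the origin and is $\delta$-close to $\T$ on $\T_{2R}$, it equals $\T$. The last claim follows from this convergence, \eqref{flat} and the choice of $R$.
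\end{proof}

Next we transfer Lemma \ref{lem:model} to the flow. For a symmetric function $f$ on $M_t$ let
\[
\|f\|_*^2=\int_{M_t}|\nabla f|^2+\eps^{-2}\int_{\text{cores}}f^2,\qquad b_i^\pm(f)=\eps^{-3/2}\int_{M_t}f\Phi_i^\pm .
\]
In the coordinates $Y^\pm$ these correspond to the $\mathcal X$-norm of $\eps^{-1/2}f$ and to its integral against $\Phi_i$ over one period. Integrating along the wings from the cores, we find
\begin{equation}\label{hardy}
\int f(\sigma,\theta)^2\,d\theta\leq Cd\,\|f\|_*^2,\qquad\int_{\{d\leq\rho\}}f^2\leq C\rho^2\|f\|_*^2\quad\text{for }\rho\geq\eps .
\end{equation}

\begin{lemma}\label{lem:coercive}
At every time of an admissible flow and for every symmetric $f$ it holds $\int|A|^2f^2\leq C\|f\|_*^2$ and
\[
Q(f)+C_0\sum_{i\geq0,\pm}b_i^\pm(f)^2\geq c_0\|f\|_*^2-C_\Lambda\int_{M_t}f^2 .
\]
\end{lemma}

\begin{proof}
On the wings let $\bar f$ be the mean of $f$ in $\theta$. By periodicity $\int(f-\bar f)^2\leq C\eps^2\|f\|_*^2$. By \eqref{Aest} it holds $\int|A|^2d\leq C$. So the first claim follows from \eqref{hardy} and $\eps|A|\leq C$. If we treat the regions $d\leq\sqrt\eps$ and $d>\sqrt\eps$ separately, the same estimates give for $\rho\geq R$
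\begin{equation}\label{tail}
\int_{\{d>\rho\eps\}}|A|^2f^2\leq C\Big(\sup_{\{d>\rho\eps\}}\eps^2|A|^2+e^{-c\rho}+\sqrt\eps\Big)\|f\|_*^2+C\sup\bar f^2 .
\end{equation}

Fix $\Lambda$ so large that Lemma \ref{lem:model} holds with $\Phi_i$ in place of $\vphi_i$ and $2c_0$ in place of $3c_0$. If the second claim fails, there are surfaces with $T\to0$ and functions $f_k$ on them with
\[
\|f_k\|_*=1,\qquad Q(f_k)+C_0\sum b_i^\pm(f_k)^2+k\int f_k^2<c_0 .
\]
By the first claim $\int f_k^2\to0$. The means $\bar f_k$ are uniformly $\frac12$-H\"older continuous and $\bar f_k^2\leq Cd$, so $\sup|\bar f_k|\to0$. Along a subsequence, $\eps^{-1/2}f_k$ converges in the coordinates $Y^\pm$ to some $f^\pm\in\mathcal X$, weakly in $H^1_{loc}$ and strongly in $L^2_{loc}$, and $\beta:=\sum_\pm\|f^\pm\|_{\mathcal X}^2\leq1$. By \eqref{tail} and \eqref{flat}, $\int|A|^2f_k^2\to\sum_\pm\int_\T|A|^2(f^\pm)^2$. Therefore
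\[
Q(f_k)=1-\eps^{-2}\int_{\text{cores}}f_k^2-\int|A|^2f_k^2\ \to\ 1-\beta+\sum_\pm Q_\T(f^\pm).
\]
Hence the limit of $Q(f_k)+C_0\sum b_i^\pm(f_k)^2$ is at least $1-\beta+2c_0\beta\geq2c_0$, a contradiction.
\end{proof}

The towers move, so $H$ has a component along the Jacobi field $\nu_1$. We remove it with the help of $J=x\cdot\nu$. By Lemma \ref{lem:geom}, $J$ converges to $\pm\nu_1$ in the coordinates $Y^\pm$, and so
\begin{equation}\label{JPhi}
\eps^{-1}\int J\Phi_0^\pm=\pm1+o(1),\qquad\eps^{-1}\Big|\int J\Phi_i^\pm\Big|\leq\eta\quad\text{for }i\geq1 .
\end{equation}
Let $\lambda_\pm=\int H\Phi_0^\pm/\int J\Phi_0^\pm$ and $|\lambda|=|\lambda_+|+|\lambda_-|$. Let $\ell=\xi_+-\xi_-$ and let $S$ be the part of the film over the middle third of $I_0$. The set $M_t\setminus S$ has an outer and an inner component. Choose a smooth symmetric function $\psi$ which equals $\lambda_+$ on the former and $\lambda_-$ on the latter, with $|\psi|\leq|\lambda|$ and $|\nabla\psi|\leq C|\lambda|/\ell$. For the rest of the section let
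\[
f=H-\psi J,\qquad a=\big(b_i^\pm(f)\big)_{i\geq1,\pm}\in\R^{2N}.
\]
Note that $b_0^\pm(f)=0$. The vector $a$ measures the unstable components of the velocity.

\begin{lemma}\label{lem:energy}
Along an admissible flow it holds
\[
\frac d{dt}\int_{M_t}H^2\leq-c_0\|f\|_*^2+2C_0|a|^2+C_\Lambda .
\]
\end{lemma}

\begin{proof}
Let $B=1+\|f\|_*$. We first show that
\begin{equation}\label{lambda}
|\lambda|^2\leq CB .
\end{equation}
For a fixed small $\rho_0$ it holds $|J|\geq c$ on the part of the petals where $d\leq\rho_0$, because $\sin\alpha_i\neq0$. Integrating $(\psi J)^2\leq2H^2+2f^2$ over the part where $d\leq\rho$ and using \eqref{hardy}, we get $|\lambda|^2\rho\leq C(1+\rho^2B^2)$ for $2R\eps\leq\rho\leq\rho_0$. If $\rho_0/B\geq2R\eps$, we choose $\rho=\rho_0/B$. Otherwise the definition of $\lambda_\pm$ gives $|\lambda|^2\leq C\eps^{-1}\int H^2\leq CB$. This proves \eqref{lambda}.

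The film may be short, so the terms with $\nabla\psi$ need some care. Since $\ell\geq s\geq\eps^{1/3}$, \eqref{Aest} gives $\|A\|_{L^2(S)}+\|D^2u\|_{L^2(S)}\leq C$. On $S$ we have $|J|\leq|u|+C|u_\sigma|$ and $|u|\leq C\eps$, and by interpolation $\|u_\sigma\|_{L^2(S)}\leq C\ell\|u_{\sigma\sigma}\|_{L^2(S)}+C\ell^{-1}\|u\|_{L^2(S)}\leq C\ell$. Using also \eqref{J}, \eqref{hardy} and \eqref{lambda}, we obtain
\begin{equation}\label{film}
\ell^{-1}\|J\|_{L^2(S)}+\|\nabla J\|_{L^2(S)}\leq C,\qquad\ell^{-1}\|H\|_{L^2(S)}+\|\nabla H\|_{L^2(S)}\leq CB .
\end{equation}

Write $Q(H)=Q(f)+2Q(H,\psi J)-Q(\psi J)$. By \eqref{J}, for every function $g$,
\[
Q(g,\psi J)=-\int g\psi\,(H+x\cdot\nabla H)+\int\nabla\psi\cdot(J\nabla g-g\nabla J).
\]
For $g=H$ an integration by parts turns the first term into $\frac12\int H^2(x\cdot\nabla\psi-\psi HJ)$. Hence, by \eqref{film}, (A3) and \eqref{lambda},
\[
|Q(H,\psi J)|\leq C|\lambda|B+C|\lambda|\Big(\int H^4\Big)^{1/2}\leq CB^{3/2}+\frac14\int H^4 .
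\]
For $g=\psi J$ the second term is $\int J^2|\nabla\psi|^2\leq C|\lambda|^2$, and the first one equals
\[
\int H\big(2\psi J\,x\cdot\nabla\psi+\psi^2x\cdot\nabla J+\psi^2J(1-HJ)\big).
\]
Thus $|Q(\psi J)|\leq C|\lambda|^2(1+\int|H||A|)$. On $\{d>\sqrt\eps\}$ both $H$ and $A$ are bounded in $L^2$. The complement has area at most $C\sqrt\eps$, and there we use $|H|\leq|f|+C|\lambda|$. By Lemma \ref{lem:coercive} and \eqref{Aest},
\[
\int|H||A|\leq C+C\eps^{1/4}\Big(\int|A|^2f^2\Big)^{1/2}+C|\lambda|\int|A|\leq C\big(B^{1/2}+\eps^{1/4}B\big).
\]
Therefore $|Q(\psi J)|\leq C(B^{3/2}+\eps^{1/4}B^2)$. Now \eqref{evol} gives
\[
\frac d{dt}\int H^2=-2Q(H)-\int H^4\leq-2Q(f)+C\big(B^{3/2}+\eps^{1/4}B^2\big).
\]
Since $\int f^2\leq C(1+|\lambda|^2)\leq CB$, the claim follows from Lemma \ref{lem:coercive} and Young's inequality.
\end{proof}

\begin{lemma}\label{lem:modes}
Along an admissible flow starting from $M^p$ it holds, for $i=1,\dots,N$,
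\[
\Big|\eps^2\frac d{dt}a_i^\pm-\mu_ia_i^\pm\Big|\leq\eta\|f\|_*\qquad\text{and}\qquad|\eps a_i^\pm(0)+\mu_ip_i^\pm|\leq\eta .
\]
\end{lemma}

\begin{proof}
We drop the index $\pm$. Let $\Psi=\Phi_i-\kappa\Phi_0$, where $\kappa(t)$ is chosen so that $\int J\Psi=0$. Then $|\kappa|\leq\eta$ by \eqref{JPhi}, and $a_i=\eps^{-3/2}\int H\Psi$. By \eqref{evol},
\begin{align*}
\frac d{dt}\int H\Psi&=\int\Psi LH+\int H(\pa_t\Psi-H^2\Psi),\\
0=\frac d{dt}\int J\Psi&=\int\Psi(LJ-2H)+\int J(\pa_t\Psi-H^2\Psi).
\end{align*}
On the support of $\Psi$ it holds $f=H-\lambda J$. Subtracting $\lambda$ times the second identity from the first we get
\[
\frac d{dt}a_i=\eps^{-3/2}\int f\,\big(L\Psi+\pa_t\Psi-H^2\Psi\big)+2\lambda a_i .
\]
By the smooth convergence in Lemma \ref{lem:geom}, $\eps|H|+\eps^2|\nabla H|=o(1)$ on the supports of the $\Phi_i$ and on the cores. Hence $\eps\xi'$, $\eps^2\pa_t\Phi_i$ and $\eps^2\pa_tJ$ are $o(1)$ there, and then so are $\eps^2\kappa'$ and $\eps^2\pa_t\Psi$. Also $\eps\lambda=o(1)$. The same convergence, the equation $L\vphi_i=\mu_i\vphi_i$ and the exponential decay of $\vphi_i$ give $|\eps^2L\Psi-\mu_i\Phi_i|\leq\eta$. Finally, by \eqref{hardy},
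\[
\eps^{-3/2}\int_{\{d\leq C\Lambda\eps\}}|f|\leq C\Lambda^{3/2}\|f\|_* ,
\]
and the power of $\Lambda$ is absorbed in $\eta$. This proves the first claim. The second one follows from $\eps a_i=\eps^{-1}\int\sqrt\eps H\Psi$, \eqref{Hinit} and the orthonormality of the $\vphi_i$.
\end{proof}

It remains to show that the towers move apart. For this we let $\eps\to0$ with $T$ fixed.

\begin{lemma}\label{lem:limit}
Consider admissible flows $M^j_t$ on intervals $[0,\tau_j]$, with $\eps_j\to0$ and $\tau_j\to\tau$, extended by $M^j_t=M^j_{\tau_j}$ for $t>\tau_j$. Along a subsequence, the radii $\xi_\pm$ and the petals converge uniformly on $[0,\tau]$. The limit petals are surfaces of revolution with $H^2$ profiles. They bound a set $G_t$, and for $0<t<\tau$ they move smoothly by mean curvature in $\{z\neq0\}$. The sets enclosed by $M^j_t$ converge to $G_t$ in $L^1$, and
\[
|M^j_t|\to|\pa G_t|+2|\mathcal A_t|,\qquad\mathcal A_t=\{\xi_-(t)\leq r\leq\xi_+(t),\ z=0\}.
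\]
If $\xi_-(t)<\xi_+(t)$, then at each of the two circles the acute angles $\beta_1,\beta_2$ between the ends of a petal and $\{z=0\}$ satisfy
\begin{equation}\label{balance}
\cos\beta_1+\cos\beta_2=1,
\end{equation}
and $G_t$ does not have distributional mean curvature.
\end{lemma}

\begin{proof}
For $C\eps\leq z\leq z_0$ the petals are graphs $r=1\pm q_i(z,\theta,t)$, $i=1,2$, and the remaining parts are graphs over fixed $\sigma$-intervals. All these functions are uniformly Lipschitz in space by (A2), and their time derivatives are bounded in $L^2$ at each time by (A3). So they are uniformly H\"older continuous in space and time. Moreover $1\pm q_i=\xi_\pm+O(\eps)$ at $z=C\eps$. This gives the uniform convergence. The limits do not depend on $\theta$ by periodicity, are bounded in $H^2$ at each time by \eqref{Aest}, and are smooth solutions by the interior estimates \cite{EH}. Each limit profile is $C^1$-close to $\gamma_\pm$ and has both endpoints at $(\xi_\pm,0)$, so it is a Jordan curve with one corner.

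The film has height $O(\eps)$. By \eqref{Aest}, the gradients of the wings converge strongly in $L^2$ on $\{d\geq\rho\}$ for every $\rho>0$, while $\{d\leq\rho\}$ has area at most $C\rho$. This gives the convergence of the varifolds and of the enclosed sets.

By (A3) the first variation of the limit varifold is absolutely continuous with respect to its area. Suppose $\xi_-<\xi_+$. The singular part of the first variation of $|\pa G_t|$ is concentrated on the two circles, and its density with respect to length is the sum of the four outer conormals, $\mp2(\cos\beta_1+\cos\beta_2)\pa_r$. For $2|\mathcal A_t|$ the density is $\pm2\pa_r$. These must cancel, which proves \eqref{balance}. In particular, the first variation of $|\pa G_t|$ has a non-zero singular part.
\end{proof}

\begin{lemma}\label{lem:apart}
If $\eps$ is small enough depending on $s$, then every admissible flow satisfies $\pm(\xi_\pm(t)-1)\geq\frac34s+t$.
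\end{lemma}

\begin{proof}
It is enough to show that $\pm(\xi_\pm(t)-1)\geq s+t$ for every limit in Lemma \ref{lem:limit} with $s$ fixed. Fix the sign. The limit functions $q_i(z,t)$ are continuous on $[0,z_0]\times[0,\tau]$ and $C^1$ in $z$. They have the initial values \eqref{shifted} and satisfy $q_1(0,t)=q_2(0,t)=\pm(\xi_\pm(t)-1)$. In the interior
\[
\pa_tq_i=\frac{\pa_z^2q_i}{1+(\pa_zq_i)^2}\mp\frac1{1\pm q_i}\geq\frac{\pa_z^2q_i}{1+(\pa_zq_i)^2}-2 .
\]
For $\kappa\in(0,z_0)$ let $w_i=s+t+z(\cot\alpha_i+\kappa)+3z^2-\kappa$. Since $0<\pa_zw_i\leq\frac2{\sqrt5}+7z_0<1$, we have $\pa_tw_i=1<\pa_z^2w_i/(1+(\pa_zw_i)^2)-2$. At $t=0$ it holds $q_i>w_i$, because $z^2+s\chi(z/\sqrt s)\geq s$. At $z=z_0$ it holds $q_i-w_i\geq z_0^2-C\sqrt T>0$.

Hence a first contact between some $q_i$ and $w_i$ at a time $t<\tau$ can only occur at $z=0$. It then occurs for both $i=1,2$, and $\cot\beta_i=\pa_zq_i(0,t)\geq\cot\alpha_i+\kappa$. This gives $\cos\beta_1+\cos\beta_2>1$, which contradicts \eqref{balance}. Thus $q_i\geq w_i$, and we let $\kappa\to0$.
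\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:main}}]
Consider an admissible flow on $[0,\tau]$ which starts from $M^p$ and satisfies
\begin{equation}\label{terminal}
a(\tau)=0 .
\end{equation}
We claim that it is strictly admissible at all times and that $|p|<1$. Let $\mu=\min\mu_i$. Lemma \ref{lem:modes} gives $\eps^2\frac d{dt}|a|^2\geq\mu|a|^2-C\eta^2\|f\|_*^2$, and therefore by \eqref{terminal}
\begin{equation}\label{aest}
\eps^2|a(0)|^2+\mu\int_0^\tau|a|^2\,dt\leq C\eta^2\int_0^\tau\|f\|_*^2\,dt .
\end{equation}
Together with Lemma \ref{lem:energy} this yields for $t\leq\tau$
\[
\int_{M_t}H^2+c_0\int_0^t\|f\|_*^2\,dt'\leq K_0+C_\Lambda T+C\eta^2\int_0^\tau\|f\|_*^2\,dt' .
\]
Choose first $\Lambda$ large and then $T$ small, so that $\eta$ is small and $C_\Lambda T\leq\frac12$. Taking $t=\tau$ we get $\int_0^\tau\|f\|_*^2\,dt\leq2(K_0+1)/c_0$. It follows that $\int_{M_t}H^2\leq K_0+1<K$ for all $t\leq\tau$. By \eqref{aest} also $\eps|a(0)|\leq C\eta$, so that $|p|\leq C\eta<1$ by Lemma \ref{lem:modes}. The other inequalities are strict by Lemmas \ref{lem:geom} and \ref{lem:apart}, and the claim follows.

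Now fix $s$ and $\eps$. Let $\mathcal K$ be the set of all $(p,\tau)$, with $|p|\leq1$ and $\tau\in[0,T]$, for which the flow starting from $M^p$ exists and is admissible on $[0,\tau]$. The mean curvature flow preserves symmetry and embeddedness, depends continuously on the initial surface, and can be continued as long as $|A|$ is bounded. Since $|A|\leq C/\eps$ on admissible surfaces, $\mathcal K$ is compact, and $a=a(p,\tau)$ is continuous on it. Let $\mathcal O$ be the interior of $\mathcal K$ relative to $\R^{2N}\times[0,T]$, and let $\mathcal O_\tau$ be its slices. By the claim, all zeros of $a$ lie in $\mathcal O$. By the general homotopy invariance of the Brouwer degree, $\deg(a(\cdot,\tau),\mathcal O_\tau,0)$ does not depend on $\tau$. The slice $\mathcal O_0$ is the open unit ball, and by Lemma \ref{lem:modes} the degree for $\tau=0$ is that of the linear isomorphism $p\mapsto(-\mu_ip_i^\pm)$. Hence $\mathcal O_T$ is not empty. The bounds for $\xi_\pm$ follow from Lemma \ref{lem:apart}.
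\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm3}}]
Apply Proposition \ref{prop:main} with $s_j\to0$, let $F^j_t$ be the enclosed sets, and pass to a subsequence as in Lemma \ref{lem:limit}. In the limit $G_0=G$ and $\xi_\pm(0)=1$, while $\xi_-(t)\leq1-t$ and $\xi_+(t)\geq1+t$. Thus $\mathcal A_t$ has area $\pi(\xi_+^2-\xi_-^2)\geq2\pi t$, and all claims follow from Lemma \ref{lem:limit}.
\end{proof}

\section{Construction of the flat flow}

We keep the sets $F^j_t$ from the previous proof. To obtain a single initial set, we change the phase of $G$ on a set $D_j$ which fills $F^j_0\Delta G$ except for a very thin gap. With time step $h_j$ the scheme closes the gap at once, so that in effect it starts from $F^j_0$. With the later, much smaller time steps the gap is resolved, and $\pa D_j$ disappears without touching the rest of the surface. The first of these facts is the content of the next lemma.

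\begin{lemma}\label{lem:switch}
Let $F\subset\R^3$ be bounded, open and smooth, let $Z$ be a compact set of measure zero, and let $\eta>0$. For every sufficiently small $h$ there is $\kappa>0$ with the following property. If $F'$ is open and $F'\Delta F\subset\Nb_\kappa(Z)$, then every minimizer $E$ of $\F_h(\cdot,F')$ satisfies $E\Delta F\subset\Nb_\eta(\pa F)$.
\end{lemma}

\begin{proof}
Fix $h$, and consider such sets $F'_k$ with $\kappa_k\to0$ and corresponding minimizers $E_k$. All these sets lie in a fixed ball, and $F'_k\to F$ in $L^1$. Along a subsequence, $\dist(\cdot,\pa F_k')$ converges locally uniformly to a function $w\geq\dist(\cdot,\pa F\cup Z)$. Since $h$ is fixed, the $E_k$ are almost minimizers of the perimeter with uniform constants. So we may assume that $E_k\to E$ in $L^1$ and $\pa E_k\to\pa E$ in the Hausdorff sense \cite[Chapter 21]{Ma}. The set $E$ minimizes $P(E)+\frac1h\int_{E\Delta F}w\,dx$. Comparison with $F$ gives
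\[
\int_{E\Delta F}\dist(x,\pa F\cup Z)\,dx\leq hP(F).
\]
Hence $|E\Delta F|\leq\omega(h)$, where $\omega$ depends only on $F$ and $Z$ and tends to zero with $h$.

Suppose that $x\notin E$ and $B_{\eta/2}(x)\subset F$. For $\rho<\eta/2$, adding $B_\rho(x)$ to $E$ does not increase the volume term, so $P(E)\leq P(E\cup B_\rho(x))$. By the isoperimetric inequality, the positive function $v(\rho)=|B_\rho(x)\setminus E|$ then satisfies $v^{2/3}\leq Cv'$, and thus $v(\eta/2)\geq c\eta^3$. This is impossible when $\omega(h)<c\eta^3$. In the same way there is no $x\in E$ with $B_{\eta/2}(x)\cap F=\emptyset$. Therefore $E\Delta F\subset\Nb_{\eta/2}(\pa F)$, and $E_k\Delta F\subset\Nb_\eta(\pa F)$ for large $k$. Since the sequence was arbitrary, the lemma follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
Fix a closed ball in $G$. By decreasing $T$ we may assume that its mean curvature flow is not extinct at time $T$. Let $Z_j=\pa G\cup\pa F^j_0$. By the construction of the initial surfaces there are $\rho_j\to0$ such that
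\begin{equation}\label{local}
F^j_0\Delta G\subset\Nb_{\rho_j/2}(\Gamma)\qquad\text{and}\qquad\Ha^2\big(Z_j\cap\Nb_{\rho_j}(\Gamma)\big)\leq C\rho_j .
\end{equation}
For open sets $F$ and $D$ write $F\star D=(F\setminus\overline D)\cup(D\setminus\overline F)$. We pass to a subsequence and choose smooth open sets $D_j$ and numbers $h_j,\kappa_j$ by induction. To begin with, take $\rho_1$ so small that $\rho_1^2<t_0$, $\rho_1<\frac14$, and $\Nb_{2\rho_1}(\Gamma)$ does not meet the fixed ball.

Assume that $D_1,\dots,D_{j-1}$ have been chosen, and that their closures are pairwise disjoint subsets of $\Nb_{\rho_1}(\Gamma)\setminus\pa G$. Choose the next element of the subsequence so that $\Nb_{\rho_j}(\Gamma)$ does not meet these closures and, if $j\geq2$, so that $\rho_j<\min\{\kappa_{j-1},\rho_{j-1}/2\}$. Then
\[
\tilde F^j=F^j_0\star(D_1\cup\dots\cup D_{j-1})
\]
is a smooth open set whose boundary is the disjoint union of $\pa F_0^j$ and $\pa D_1,\dots,\pa D_{j-1}$.

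Let $U$ be the viscosity solution associated with $\tilde F^j$ in Proposition \ref{prop:level}. The level set flow of a disjoint union of compact sets is the union of their level set flows, and it agrees with the smooth flow as long as the latter exists \cite{ES1,Ilm}. The torus $\pa\Nb_\rho(\Gamma)$ has mean curvature greater than $1/(2\rho)$ for $\rho<\frac14$, so the tori with $\rho=(\rho_1^2-t)^{1/2}$ are outer barriers. Hence the flows of the $\pa D_i$ are empty for $t\geq t_0$, and $\{U(\cdot,t)=0\}=\pa F^j_t$ for $t\in[t_0,T]$. This surface is connected, $U$ is positive at infinity, and $U$ is negative at the center of the fixed ball. Therefore $\{U(\cdot,t)<0\}=F^j_t$ for $t\in[t_0,T]$.

By Proposition \ref{prop:level}, if $\eta$ and then $h$ are small enough, every approximate flat flow with $E_1^h\Delta\tilde F^j\subset\Nb_\eta(\pa\tilde F^j)$ is as close to $F^j_t$ in $L^1$ as we wish, uniformly for $t\in[t_0,T]$. We may bound the perimeter from below by testing with a smooth extension of the normal of $\pa F^j_t$ of length at most one. Using Lemma \ref{lem:switch} with $F=\tilde F^j$ and $Z=Z_j$, we thus find $h_j<1/j$ and $\kappa_j>0$ with the following property. If $E_0$ is open and
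\begin{equation}\label{near}
E_0\Delta\tilde F^j\subset\Nb_{\kappa_j}(Z_j),
\end{equation}
then every approximate flat flow starting from $E_0$ with time step $h_j$ satisfies
\begin{equation}\label{follow}
|E^{h_j}_t\Delta F^j_t|\leq\frac1j\qquad\text{and}\qquad P(E^{h_j}_t)\geq P(F^j_t)-\frac1j\qquad\text{for all }t\in[t_0,T].
\end{equation}

To complete the induction step, consider the open set $O_j=(F^j_0\Delta G)\setminus Z_j$. Since $Z_j$ is piecewise smooth, \eqref{local} gives $|O_j\cap\Nb_\kappa(Z_j)|\leq C\rho_j\kappa$ for some small $\kappa\leq\kappa_j$. Let $g$ be a mollification of $\dist(\cdot,Z_j)$ which differs from it by less than $\kappa/4$. By the coarea formula and Sard's theorem there is $l\in(\kappa/4,\kappa/2)$ such that $D_j=O_j\cap\{g>l\}$ is smooth and $\Ha^2(\pa D_j)\leq C\rho_j$. Moreover
\begin{equation}\label{Dj}
O_j\setminus\Nb_{\kappa_j}(Z_j)\subset D_j\subset\overline{D_j}\subset O_j .
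\end{equation}

Now define
\[
E_0=G\star\bigcup_{j\geq1}D_j .
\]
The sets $D_j$ accumulate only at $\Gamma$. So $\pa E_0=\pa G\cup\bigcup_j\pa D_j$ is smooth away from $\Gamma$, and it has finite area because $\sum_j\rho_j<\infty$. For $i>j$ it holds $D_i\subset\Nb_{\kappa_j}(\Gamma)\subset\Nb_{\kappa_j}(Z_j)$. Together with \eqref{Dj} this shows that $E_0$ satisfies \eqref{near} for every $j$. By \eqref{follow} and Theorem \ref{thm3}, for $t\in[t_0,T]$ the sets $E^{h_j}_t$ converge to $E_t=G_t$, which does not have distributional mean curvature, and
\[
\liminf_{j\to\infty}P(E^{h_j}_t)\geq\lim_{j\to\infty}P(F^j_t)=P(G_t)+2\Ha^2(\mathcal A_t)\geq P(E_t)+4\pi t .
\]
By Fatou's lemma and the lower semicontinuity of the perimeter, \eqref{hyp} fails for every flat flow obtained along a subsequence of $(h_j)$. Such flat flows exist by \cite{ATW,LS}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
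Let $(E^h_k)_k$ be a discrete flow in $\R^3$ starting from the set $E_0$ above, with $h=h_j$ small. All these sets lie in the ball $B_2$. In the torus $\R^3/(40\Z)^3$ let $W=\{|x_3|<10\}$ and
\[
\hat E^h_k=\big(W\setminus\overline{E^h_k}\big)\cup\big(E^h_k+(0,0,20)\big).
\]
Then $|\hat E^h_k|=|W|$ for every $k$. We claim that $\hat E^h_{k+1}$ minimizes $\F_h(\cdot,\hat E^h_k)$ even without the constraint. A minimizer differs from $\hat E^h_k$ only within distance $C\sqrt h$ of $\pa\hat E^h_k$. So the problem splits into independent problems near the two planes $\{x_3=\pm10\}$ and in the two balls of radius three centered at the origin and at $(0,0,20)$. Near the planes the planes themselves are optimal. In the balls we have the problem of minimizing $\F_h(\cdot,E^h_k)$ in $\R^3$, since $\F_h$ does not change when both sets are replaced by their complements. This proves the claim.

Therefore $(\hat E^h_t)_{t\geq0}$ is an approximate flat flow with volume constraint, and it inherits the convergence and the properties (i) and (ii) from Theorem \ref{thm1}. For $n>2$ we take the products $\hat E^h_k\times(\R/\Z)^{n-2}$. They are again minimizers, because the distance function does not depend on the new variables and the perimeter of any competitor is at least the integral of the perimeters of its three-dimensional slices.
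\end{proof}

\end{document}
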